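\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\HH}{\mathsf{H}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\jm}{\langle m\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The exact range of decay for Klein-Gordon fields\\ on Kerr-AdS spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines on which subextremal Kerr-AdS spacetimes the solutions of $\Box_g\psi+\frac{\alpha}{l^2}\psi=0$ decay. We treat Dirichlet conditions for all $\alpha\le\frac94$ and Neumann conditions for all $\frac54<\alpha<\frac94$. If $r_+^2\ge|a|l$, we prove that the non-degenerate energy is uniformly bounded, and that it decays at the sharp rate $(\log t^\star)^{-2n}$ for data with $n$ additional derivatives. This includes the black holes which saturate the Hawking-Reall bound, where the Killing energy loses coercivity at infinity. If $r_+^2<|a|l$, we prove that there is an exponentially growing mode for every such mass and every sufficiently large azimuthal number.
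\end{abstract}

\tableofcontents

\section{Introduction}
The long time behaviour of the massive wave equation
\begin{equation}\label{kg}
\Box_g\psi+\frac{\alpha}{l^2}\psi=0
\end{equation}
on a Kerr-AdS black hole with parameters $(M,a,l)$, $|a|<l$, depends on how the horizon radius $r_+$ compares with $\sqrt{|a|l}$. Hawking and Reall \cite{HR} observed that for $r_+^2>|a|l$ the Killing field $K$ generating the horizon is timelike in the whole exterior, and argued that this should make the black hole stable. The following has been proved since.

\begin{enumerate}[(a)]
\item \emph{Dirichlet conditions, $r_+^2>|a|l$, $\alpha<\frac94$.} Solutions are bounded \cite{Hol,HW}. Holzegel and Smulevici \cite{HS} proved that the energy decays like $(\log t^\star)^{-2}$ if $\alpha\le1$, or $\alpha\le2$ and $|a|<l/2$, or $a$ is small. In \cite{HS2} they state this estimate without the additional restrictions and prove that the rate is sharp.
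\item \emph{Neumann conditions, $r_+^2>|a|l$.} Holzegel and Warnick \cite{HW} proved boundedness for small $|a|/l$ and conjectured it for all $|a|<l$. Warnick \cite{War2} upgraded their result to decay without a rate.
\item \emph{The range $r_+^2<|a|l$.} Dold \cite{Dold}, building on \cite{SR}, constructed growing Dirichlet modes for a given mass when the bound is slightly violated, and on a given spacetime for an open set of masses. For a given mass he also found spacetimes with growing Neumann modes. He left open whether there are growing modes for every spacetime and every mass.
\end{enumerate}
The arguments behind (a) and (b) use the strict inequality: the lower bound for the potential in \cite{HS}, for instance, is proportional to $r_+^4-a^2l^2$. The question of decay for $r_+^2=|a|l$ is raised in \cite{Dold}. In this paper we settle the remaining cases for subextremal black holes.

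\subsection{Logarithmic decay}
We encode both the mass and the boundary condition in one number $h>\frac12$, by requiring
\[
\alpha=h(3-h),\qquad \psi\sim r^{-h}\quad\text{as }r\to\infty .
\]
Thus $h>\frac32$ is the Dirichlet problem with $\alpha<\frac94$, and $\frac12<h<\frac32$ is the Neumann problem with $\frac54<\alpha<\frac94$. The value $h=\frac32$ is the Breitenlohner-Freedman endpoint $\alpha=\frac94$, with the logarithmic branch excluded.

Let $E[\psi](t^\star)$ be the non-degenerate energy on the slice $\Sigma_{t^\star}$, defined in Section \ref{sec:norms}. Finite energy solutions are defined in Section \ref{sec:wp}. With $T=\partial_{t^\star}$ and $\Phi=\partial_\phi$, set
\[
\mathcal E_n[\psi]=\sum_{j=0}^n\Big(E[T^j\psi](0)+E[\Phi^j\psi](0)\Big).
\]

\begin{theorem}\label{thm1}
Consider a Kerr-AdS spacetime with $|a|<l$ and
\begin{equation}\label{HRb}
r_+^2\ge|a|l ,
\end{equation}
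and let $h>\frac12$. Every finite energy solution of \eqref{kg} satisfies, for all integers $n\geq1$,
\begin{align}
E[\psi](t^\star)&\le C\,E[\psi](0) &&\text{for } t^\star\ge0,\label{bounded}\\
E[\psi](t^\star)&\le C_n(\log t^\star)^{-2n}\,\mathcal E_n[\psi] &&\text{for } t^\star\ge2.\label{decay}
\end{align}
The constants depend only on $M,a,l,h$ and, where indicated, on $n$. The rate is optimal:
\begin{equation}\label{sharp}
\limsup_{t^\star\to\infty}\ (\log t^\star)^{2n}\sup_{0<\mathcal E_n[\psi]<\infty}\frac{E[\psi](t^\star)}{\mathcal E_n[\psi]}>0 .
\end{equation}
\end{theorem}

For $h>\frac32$ the energy $E$ is equivalent to that of \cite{HS}, and $\mathcal E_1$ is bounded by their second order energy $E_2$. Theorem \ref{thm1} therefore contains the main theorem of \cite{HS}. The cases which go beyond \cite{HS,HS2} are equality in \eqref{HRb}, Neumann conditions, and $\alpha=\frac94$.

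\subsection{Exponentially growing solutions}
Condition \eqref{HRb} cannot be relaxed for any mass or for either boundary condition.

\begin{theorem}\label{thm2}
Consider a subextremal Kerr-AdS spacetime with $|a|<l$ and $r_+^2<|a|l$, and let $h>\frac12$. There is an $m_0$ such that, for every integer $m$ with $|m|\ge m_0$, equation \eqref{kg} has a non-zero finite energy solution
\[
\psi=e^{-i\omega t^\star}e^{im\phi}\,\Psi(r,\theta)\qquad\text{with }\Im\omega>0 .
\]
\end{theorem}

These modes have $\mathcal E_n[\psi]<\infty$ for all $n$. Since data with $\mathcal E_1<\infty$ are dense in the energy space, the two theorems give the following classification.

\begin{corollary}
On a subextremal Kerr-AdS spacetime, and for any $h>\frac12$, the following are equivalent: (i) $r_+^2\ge|a|l$; (ii) every finite energy solution has bounded energy; (iii) the energy of every finite energy solution tends to zero; (iv) the estimates \eqref{decay} hold; (v) there is no exponentially growing mode.
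\end{corollary}

Extremal black holes, all of which violate \eqref{HRb}, and Robin conditions are not considered here.

\subsection{Ideas of the proof and related work}
We deduce decay from a bound which is exponential in the frequency, by interpolating with boundedness. This scheme is that of \cite{HS}. Bounds of this type go back to Burq \cite{Burq}; see \cite{Gan3,GH} for other black hole settings. We also use the redshift of Dafermos and Rodnianski \cite{DR}, and the proof of \eqref{sharp} adapts the quasimodes of \cite{HS2,Gan1}. Three further ingredients are needed.

\emph{A global twisting function.} Following \cite{BF,War1,HW}, we write $\psi=fv$. We find an explicit $f$ for which the potential in the equation for $v$ is positive for all $h$ and all parameters satisfying \eqref{HRb} (Lemma \ref{lem:twist}). The resulting positivity of the $K$-energy is the property to which the Neumann conjecture is reduced in \cite{HW}.

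\emph{Boundedness at the threshold.} If $r_+^2=|a|l$, then $K$ is null at the equator of the conformal boundary, and the $K$-energy no longer controls $\Phi\psi$. By an uncertainty principle it still controls half a $\Phi$-derivative. The stationary equation gains another half at frequencies just below the superradiant threshold. Together these bound the flux of $T$-energy through the horizon. The idea of proving boundedness by estimating only the superradiant frequencies comes from \cite{DR2}.

\emph{From negative energy to growth.} If $r_+^2<|a|l$, the $K$-energy takes negative values. This was used in \cite{GHIW} to exclude decay of gravitational perturbations; see \cite{Graf} for stationary gravitational modes. We show that if there were no growing mode, the matrix elements of the resolvent, multiplied by the frequency with respect to $K$, would have non-negative imaginary part. This would force the $K$-energy to be non-negative. The argument is modelled on the classical link between passive systems and Herglotz functions, and its conclusion is a form of the Kelvin-Tait-Chetaev principle of mechanics. As in Warnick \cite{War2}, we regard modes as eigenfunctions of the generator of the evolution on a regular foliation; see also \cite{Gan2}.

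\subsection{Outline}
Sections \ref{sec:kads}--\ref{sec:wp} introduce the metric, the norms and the energy identities. In Section \ref{sec:pre} we separate variables and study the potential. Section \ref{sec:all} contains estimates valid on every subextremal spacetime, and Section \ref{sec:near} those which use \eqref{HRb}. Theorem \ref{thm1} is proved in Section \ref{sec:proof1}. Theorem \ref{thm2} is proved in Section \ref{sec:proof2}, which does not depend on Sections \ref{sec:near} and \ref{sec:proof1}.

\section{The Kerr-AdS family of spacetimes}\label{sec:kads}
By scaling we take $l=1$ from now on. Constants $c,C>0$, and those implicit in $\lesssim$ and $\sim$, depend only on $M,a,h$ unless stated otherwise. A prime on a function of $r$ denotes $d/dr$.

\subsection{The parameter space}
Let $M>0$ and $|a|<1$, and put
\[
\Delta_-=(r^2+a^2)(1+r^2)-2Mr,\qquad \Delta_\theta=1-a^2\cos^2\theta,
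\]
as well as $\Xi=1-a^2$ and $\Sigma=r^2+a^2\cos^2\theta$. Let $r_+>0$ be the largest root of $\Delta_-$. Then
\begin{equation}\label{D1}
\Delta_-=(r-r_+)D_1,\qquad D_1=r^3+r_+r^2+(r_+^2+a^2+1)r-\frac{a^2}{r_+}.
\end{equation}
We always assume that the black hole is \emph{subextremal}, meaning $D_1(r_+)>0$. Then $D_1\sim r^3$ on $[r_+,\infty)$. Condition \eqref{HRb} gives $r_+^2\geq a^2$ and hence implies subextremality.

\subsection{The metric}
We use the Kerr-AdS-star coordinates $(t^\star,r,\theta,\phi)\in\mathbb R\times[r_+,\infty)\times\mathbb S^2$ of \cite[Section 2]{HS}. The future event horizon is $\mathcal H^+=\{r=r_+\}$, and $\Sigma_{t^\star}$ denotes a level set of $t^\star$. The volume element is $\Xi^{-1}\Sigma\,dt^\star dr\,d\varsigma$, where $d\varsigma=\sin\theta\,d\theta\,d\phi$. The rescaled inverse metric $G=\Sigma g^{-1}$ is
\begin{equation}\label{G}
G=\Delta_-Z\otimes Z+Z\otimes Y+Y\otimes Z+\Delta_\theta\,\partial_\theta\otimes\partial_\theta+\frac1{\Delta_\theta}\Big(a\sin\theta\,T+\frac{\Xi}{\sin\theta}\Phi\Big)^{\otimes2},
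\end{equation}
where $Z=\partial_r-(1+r^2)^{-1}T$ and $Y=(r^2+a^2)T+a\Xi\Phi$. The index $0$ will refer to $t^\star$ and the indices $i,j$ to the other coordinates. Since $\sin^2\theta\le\Delta_\theta$,
\[
\beta:=-G^{00}=\frac{r^2+a^2}{1+r^2}+\frac{2Mr}{(1+r^2)^2}-\frac{a^2\sin^2\theta}{\Delta_\theta}\ge\frac{\Xi r^2}{1+r^2},
\]
so $\beta\sim1$. Moreover
\[
b:=G^{0i}\partial_i=\frac{2Mr}{1+r^2}\partial_r+a\Xi\Big(\frac1{\Delta_\theta}-\frac1{1+r^2}\Big)\Phi .
\]
If $\mathring\nabla$ denotes the gradient on the unit sphere, then
\begin{equation}\label{Tfar}
G^{ij}\partial_iu\,\partial_j\bar u\sim r^4|\partial_ru|^2+|\mathring\nabla u|^2\qquad\text{for large } r.
\end{equation}
The Hawking-Reall vectorfield is
\[
K=T+\Omega\Phi,\qquad \Omega=\frac{a\Xi}{r_+^2+a^2}.
\]
On $\mathcal H^+$ we have $Y=(r_+^2+a^2)K$.

\section{The norms}\label{sec:norms}
\subsection{The twisting function}
Let
\[
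p=r(r^2+a^2)-r_+(r_+^2+a^2)=(r-r_+)p_1,\qquad p_1=r^2+r_+r+r_+^2+a^2 .
\]
By \eqref{D1}, $D_1=rp_1+r-a^2/r_+$. Hence $p/\Delta_-=p_1/D_1$ is smooth on $[r_+,\infty)$ and equals $r^{-1}+O(r^{-3})$. Define $\varrho(r)>0$ and $f(r,\theta)$ by
\[
\frac{\varrho'}{\varrho}=\frac{p}{\Delta_-},\qquad \varrho=r\big(1+O(r^{-2})\big),\qquad f=\big(\varrho\sqrt{\Delta_\theta}\big)^{-h}.
\]

\begin{lemma}\label{lem:twist}
We have $-\Sigma f^{-1}(\Box_g+\alpha)f=W:=W_1(r)+W_2(\theta)$, where
\begin{align*}
W_1&=\frac{h^2}{D_1}\Big[\Xi r^3+\frac{r_+^4-a^2}{r_+}\,r^2+(r_+^4-a^4)\,r+r_+(r_+^2+a^2)^2\Big],\\
W_2&=\frac{h^2\,\Xi\,a^2\cos^2\theta}{\Delta_\theta}.
\end{align*}
Both functions are bounded and $W_2\ge0$. If \eqref{HRb} holds, then $W_1\ge c>0$.
\end{lemma}

\begin{proof}
Let $\ell=\log(\varrho\sqrt{\Delta_\theta})$. Then $\Delta_-\partial_r\ell=p$ and $\Delta_\theta\partial_\theta\ell=a^2\cos\theta\sin\theta$, so
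\[
\Sigma\,\Box_g\ell=p'+\frac{1}{\sin\theta}\partial_\theta\big(a^2\cos\theta\sin^2\theta\big)=3r^2+3a^2\cos^2\theta=3\Sigma .
\]
Since $f=e^{-h\ell}$ and $\alpha=3h-h^2$, it follows that
\[
W=h^2\big(\Sigma-G(d\ell,d\ell)\big)=h^2\Big(r^2-\frac{p^2}{\Delta_-}\Big)+h^2a^2\cos^2\theta\Big(1-\frac{a^2\sin^2\theta}{\Delta_\theta}\Big).
\]
The second term is $W_2$. The first is $h^2/D_1$ times
\[
r^2D_1-pp_1=p_1\big(r_+(r_+^2+a^2)-a^2r\big)+r^3-\frac{a^2}{r_+}r^2 ,
\]
which expands to the stated cubic. Under \eqref{HRb} we have $r_+^4\ge a^2\ge a^4$. All coefficients of the cubic are then non-negative, and the leading one is positive.
\end{proof}

\subsection{The energy}
Let $d\mu=f^2\,dr\,d\varsigma$. Let $\LL=L^2(d\mu)$, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$, linear in the first argument. Let $\HH$ be the space of all $u\in H^1_{loc}$ with
\[
\|u\|_\HH^2=\|r^2\partial_ru\|^2+\|\mathring\nabla u\|^2+\|u\|^2<\infty .
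\]
For $\psi=fv$ we define
\[
E[\psi](t^\star)=\|v(t^\star)\|_\HH^2+\|Tv(t^\star)\|^2 .
\]
We write $E_{\{\dots\}}$ for the part of this integral over the indicated range of $r$. For traces on the horizon we use
\[
\langle u,\eta\rangle_+=(r_+^2+a^2)\int_{r=r_+}u\,\bar\eta\,f^2d\varsigma,\qquad \|u\|_+^2=\langle u,u\rangle_+ .
\]

For $h<\frac32$, $\HH$ is the twisted space of \cite{War1,HW}. For $h>\frac32$, Hardy's inequality gives $\|ru\|\lesssim\|u\|_\HH$. In that case functions vanishing for large $r$ are dense in $\HH$, and
\[
E[\psi]\sim\int_{\Sigma_{t^\star}}\Big(r^{-2}|T\psi|^2+r^2|\partial_r\psi|^2+r^{-2}|\mathring\nabla\psi|^2+|\psi|^2\Big)r^2dr\,d\varsigma ,
\]
which is the energy of \cite{HS}.

For functions of $r$ alone, $\|\cdot\|$ denotes the norm of $L^2(w\,dr)$, where $w=\varrho^{-2h}\sim r^{-2h}$. We let $\HH_{rad}$ be the space of $y(r)$ with $\|y\|+\|r^2y'\|<\infty$.

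\begin{lemma}[Uncertainty principle]\label{lem:unc}
For $y\in\HH_{rad}$,
\begin{equation}\label{unc}
\|y\|^2\lesssim\|y/r\|\Big(\|y/r\|+\big\|\sqrt{\Delta_-}\,|y|'\big\|\Big).
\end{equation}
The same inequality holds on $\HH$, and the embedding $\HH\subset\LL$ is compact.
\end{lemma}

\begin{proof}
Integrate the derivative of $(r-r_+)r^{-2h}|y|^2$. Since $r^{-2h}|y|^2$ is integrable, the term at infinity vanishes along a sequence. We obtain
\[
(2h-1)\int r^{-2h}|y|^2dr=2hr_+\int r^{-2h-1}|y|^2dr+2\int(r-r_+)r^{-2h}|y|\,|y|'\,dr .
\]
Now use $h>\frac12$, the bound $r-r_+\lesssim\sqrt{\Delta_-}/r$ and Cauchy-Schwarz. Integration over the sphere gives the inequality on $\HH$. If $u_n\rightharpoonup0$ in $\HH$, then $\|u_n/r\|\to0$ by Rellich's theorem, and hence $\|u_n\|\to0$.
\end{proof}

\section{Well-posedness and energy identities}\label{sec:wp}
By Lemma \ref{lem:twist}, equation \eqref{kg} for $\psi=fv$ reads
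\begin{equation}\label{Pv}
\mathcal Pv:=-\Sigma f^{-2}\nabla^\nu(f^2\nabla_\nu v)+Wv=\beta\,T^2v-\mathsf B\,Tv+\mathsf Av=0 .
\end{equation}
Here $\mathsf B=2b+\operatorname{div}_\mu b$, which satisfies $|\mathsf Bu|\lesssim|\partial_ru|+|\Phi u|+|u|$, and $\mathsf A$ is the spatial operator associated with the form
\[
\mathsf a(u,\eta)=\int\big(G^{ij}\partial_iu\,\partial_j\bar\eta+Wu\bar\eta\big)d\mu .
\]
Call $\eta\in\HH$ a \emph{test function} if it vanishes near $r=r_+$. Let $\DD$ be the space of $u\in\HH$ for which there is $\mathsf Au\in\LL$ with $\mathsf a(u,\eta)=\langle\mathsf Au,\eta\rangle$ for all test functions. A \emph{finite energy solution} is a function $\psi=fv$ with $v\in C^0([0,\infty);\HH)\cap C^1([0,\infty);\LL)$ and
\[
T^2\langle\beta v,\eta\rangle-T\langle\mathsf Bv,\eta\rangle+\mathsf a(v,\eta)=0
\]
for all test functions, in the sense of distributions in $t^\star$. Test functions need not vanish near infinity. For $h<\frac32$ this imposes the Neumann condition $r^{4-2h}\partial_rv\to0$ in its usual weak form. For $h\ge\frac32$, membership of $\HH$ excludes the slowly decaying branch.

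\begin{proposition}\label{prop:wp}
Each pair $(v,Tv)|_{t^\star=0}\in\HH\times\LL$ determines a unique finite energy solution. The solutions form a strongly continuous semigroup on $\HH\times\LL$, with generator
\[
\mathcal A(u_0,u_1)=\big(u_1,\ \beta^{-1}(\mathsf Bu_1-\mathsf Au_0)\big)\quad\text{on the domain }\DD\times\HH .
\]
\end{proposition}

\begin{proof}
For $h\ne\frac32$, well-posedness is proved in \cite{War1}; see \cite[Theorem 1.1]{HW}. The following standard argument covers all $h$. Consider first the region $r>R$, for large $R$, with the auxiliary condition $v|_{r=R}=0$. There $\mathsf a+C\langle\cdot,\cdot\rangle$ is equivalent to the inner product of $\HH$ by \eqref{Tfar}, and $\mathsf B$ is skew-symmetric. With the weight $\beta$ on $\LL$, the operator $\mathcal A$ is therefore skew-symmetric up to a bounded operator. The Lax-Milgram lemma, applied to $\mathsf a-s\mathsf B+s^2\beta$, shows that $s-\mathcal A$ is onto for real $s$ with $|s|$ large. Hence $\mathcal A$ generates a group, and weak solutions are unique by duality. Inserting a monotone function of $r^{-1}\pm Ct^\star$ into the energy identity shows that the speed of propagation in the variable $r^{-1}$ is finite. For short times we can thus patch these solutions with those of the ordinary Cauchy problem in $r<3R$, which needs no condition on $\mathcal H^+$. By stationarity this can be iterated.

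The weak formulation shows that the generator is a restriction of the stated operator. By uniqueness the stated operator has no large positive eigenvalue, so the two coincide.
\end{proof}

A subscript $m\in\mathbb Z$ on $\LL,\HH,\DD$ denotes the subspace where $\Phi u=imu$. These subspaces are mutually orthogonal and are preserved by the evolution. We write
\[
\omega_+=m\Omega,\qquad \jm=1+|m| .
\]
If $v$ is $C^2$ in time with values in $\HH_m$, and $v(t^\star)\in\DD$, then for \emph{all} $\eta\in\HH_m$
\begin{equation}\label{green}
\langle\mathcal Pv,\eta\rangle=\int\Big(-T(G^{0\nu}\partial_\nu v)\,\bar\eta+G^{i\nu}\partial_\nu v\,\partial_i\bar\eta+Wv\bar\eta\Big)d\mu+\langle Kv,\eta\rangle_+ .
\end{equation}
To see this, cut off $\eta$ at distance $\epsilon$ from $r_+$. The derivative of the cut-off multiplies $G^{r\nu}\partial_\nu v=\Delta_-Zv+Yv$. As $\epsilon\to0$, the first term contributes nothing because $\Delta_-=O(\epsilon)$, and the second gives the boundary term.

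For a function $u$ on a slice put $d_\omega u=du-i\omega u\,dt^\star$. Define a Hermitian form on $\HH_m$ and two energies by
\begin{gather*}
q(u,\eta)=\int\Big(G\big(d_{\omega_+}u,\overline{d_{\omega_+}\eta}\big)+Wu\bar\eta\Big)d\mu,\\
E_T=\langle\beta Tv,Tv\rangle+\mathsf a(v,v),\qquad E_K=\langle\beta Kv,Kv\rangle+q(v,v).
\end{gather*}
For $X\in\{T,K\}$ the integrand of $E_X$ equals $G(dv,d\bar v)+W|v|^2-2\Re(G^{0\nu}\partial_\nu v\,\overline{Xv})$. In particular $|E_X|\lesssim E[\psi]$, uniformly in $m$. Taking $\eta=Xv$ in \eqref{green}, we find that solutions $v\in C^2([0,\infty);\HH_m)$ satisfy
\begin{equation}\label{enid}
\frac{dE_K}{dt^\star}=-2\|Kv\|_+^2,\qquad \frac{dE_T}{dt^\star}=-2\Re\langle Kv,Tv\rangle_+ .
\end{equation}

Finally we recall the redshift. The horizon has positive surface gravity. By \cite[Theorem 7.1]{DR} there is a stationary timelike multiplier whose bulk term controls all first derivatives of $\psi$ in a region $r\le R_0$. Cut it off in $R_0\le r\le R_1$ and treat $\alpha\psi$ as a source. The associated non-negative energy $E_N$ obeys $\frac{d}{dt^\star}E_N+cE_N\le C(E_{\{R_0\le r\le R_1\}}+\|v\|^2)$, and therefore
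\begin{equation}\label{redphys}
E_{\{r\le R_0\}}(\tau)\lesssim E(0)+\sup_{0\le t^\star\le\tau}\Big(E_{\{R_0\le r\le R_1\}}(t^\star)+\|v(t^\star)\|^2\Big).
\end{equation}

\section{Preliminaries}\label{sec:pre}
\subsection{The stationary operator and the time cut-off}
For $\omega\in\mathbb C$ let $P(\omega)=\mathsf A+i\omega\mathsf B-\omega^2\beta:\DD_m\to\LL_m$, and put
\[
\sigma=\omega-\omega_+,\qquad\Lambda=1+|\omega|+|m| .
\]
Applying \eqref{green} to $v=e^{-i\omega t^\star}u$ gives
\begin{align}
\langle P(\omega)u,\eta\rangle&=\int\Big(G\big(d_\omega u,\overline{d_{\bar\omega}\eta}\big)+Wu\bar\eta\Big)d\mu-i\sigma\langle u,\eta\rangle_+\label{stat}\\
&=q(u,\eta)+\sigma q_1(u,\eta)-\sigma^2\langle\beta u,\eta\rangle-i\sigma\langle u,\eta\rangle_+ ,\label{pencil}
\end{align}
where $q_1(u,\eta)=i\int\big(G(dt^\star,d_{\omega_+}u)\,\bar\eta-u\,\overline{G(dt^\star,d_{\omega_+}\eta)}\big)d\mu$. The four forms in \eqref{pencil} are Hermitian and bounded on $\HH_m$.

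Fix a smooth non-decreasing function $\zeta$ which vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Given a solution $v$ and $\tau\ge2$, let $\chi_\tau=\zeta(t^\star)\zeta(\tau-t^\star)$ and $v^\tau=\chi_\tau v$. By \eqref{Pv}, $F:=\mathcal Pv^\tau$ satisfies
\begin{equation}\label{F}
|F|\lesssim\big(|Tv|+|\partial_rv|+|\Phi v|+|v|\big)\,\mathbf 1_{[0,1]\cup[\tau-1,\tau]}(t^\star).
\end{equation}
Let $\hat v(\omega)=(2\pi)^{-1/2}\int e^{i\omega t^\star}v^\tau dt^\star$, and define $\hat F$ in the same way. The azimuthal components satisfy $\hat v_m(\omega)\in\DD_m$ and $P(\omega)\hat v_m=\hat F_m$.

\subsection{The separation of variables}
Set
\[
k=(r^2+a^2)\omega-a\Xi m=k_++(r^2+a^2)\sigma,\qquad k_+=\omega_+(r^2-r_+^2),
\]
\[
\Theta_\omega=\frac{(a\omega\sin^2\theta-\Xi m)^2}{\Delta_\theta\sin^2\theta}=\Theta_0+\frac{a^2\omega^2\sin^2\theta-2a\Xi m\omega}{\Delta_\theta}.
\]
For real $\omega$ consider the quadratic form
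\[
\int_{\mathbb S^2}\Big(\Delta_\theta|\partial_\theta S|^2+(\Theta_\omega+W_2)|S|^2\Big)\Delta_\theta^{-h}d\varsigma
\]
on the functions $S\in H^1(\mathbb S^2)$ with $\Phi S=imS$. It has a basis of eigenfunctions $S_j$, orthonormal in $L^2(\Delta_\theta^{-h}d\varsigma)$. By min-max, the ordered eigenvalues $\lambda_j(\omega)$ are continuous in $\omega$, and
\begin{equation}\label{lam}
\lambda_j(\omega)\ge\inf_\theta\Theta_\omega\ge0 .
\end{equation}
For $u\in\DD_m$ we expand
\begin{equation}\label{expand}
u=e^{-i\omega\arctan r}\sum_jy_j(r)S_j,\qquad P(\omega)u=e^{-i\omega\arctan r}\sum_jJ_j(r)S_j .
\end{equation}
The exponential factor turns $Z$ into $\partial_r$. By \eqref{G} and \eqref{stat}, each triple $(y,J,\lambda)=(y_j,J_j,\lambda_j)$ satisfies
\begin{multline}\label{weak}
\int_{r_+}^\infty\Big(\Delta_-y'\bar\eta'+ik(y'\bar\eta-y\bar\eta')+(\lambda+W_1)y\bar\eta\Big)w\,dr-i(kwy\bar\eta)(r_+)\\
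=\int_{r_+}^\infty J\bar\eta\,w\,dr\qquad\text{for all }\eta\in\HH_{rad}.
\end{multline}
In particular $y\in H^2_{loc}(r_+,\infty)$, and
\begin{equation}\label{ode}
(w\Delta_-y')'=2ikwy'+\lambda wy+\tilde J,\qquad \tilde J:=i(kw)'y+wW_1y-wJ .
\end{equation}

\subsection{Properties of the potential}
For real $k$ we have the identity
\begin{equation}\label{square}
\Delta_-|y'|^2+ik(y'\bar y-y\bar y')=\Delta_-\Big|y'-\frac{ik}{\Delta_-}y\Big|^2-\frac{k^2}{\Delta_-}|y|^2 .
\end{equation}
The relevant potential is thus $V_\omega=\Theta_\omega-k^2/\Delta_-$. Let $\lambda_*=m^2\Xi^2r_+^4(r_+^2+a^2)^{-2}$. At $\omega=\omega_+$ we compute, using \eqref{D1},
\begin{align}
\Theta_{\omega_+}&=\lambda_*\frac{(r_+^2+a^2\cos^2\theta)^2}{r_+^4\,\Delta_\theta\sin^2\theta}\ge\frac{\lambda_*}{\sin^2\theta},\label{Thplus}\\
\frac{k_+^2}{\Delta_-}&=\lambda_*\frac{a^2}{r_+^4}\Big(1-\frac{(2r_+^2+a^2+1)r+(r_+^4-a^2)/r_+}{D_1}\Big).\label{kplus}
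\end{align}
Completing the square in the same way in $q$ gives
\begin{equation}\label{qform}
q(u,u)=\int\Big(\Delta_-|\partial_ru+im\vartheta u|^2+\Delta_\theta|\partial_\theta u|^2+(V_{\omega_+}+W)|u|^2\Big)d\mu ,
\end{equation}
where $\vartheta=\Omega\big(\frac1{1+r^2}-\frac{r+r_+}{D_1}\big)$ is smooth on $[r_+,\infty)$ and $O(r^{-4})$.

\begin{lemma}\label{lem:pot}
Assume \eqref{HRb}. Then $V_{\omega_+}\gtrsim m^2r^{-2}\sin^{-2}\theta$. Moreover there is an $R_2$, independent of $m$, such that $V_\omega\gtrsim m^2r^{-2}$ for $r\ge R_2$ and all $\omega$ between $0$ and $\omega_+$.
\end{lemma}

\begin{proof}
Since $r_+^4\ge a^2$, \eqref{kplus} gives $k_+^2/\Delta_-\le\lambda_*(1-cr^{-2})$. With \eqref{Thplus} this proves the first claim. Next, $V_\omega$ is a quadratic polynomial in $\omega$ with leading coefficient
\[
\frac{a^2\sin^2\theta}{\Delta_\theta}-\frac{(r^2+a^2)^2}{\Delta_-}\le a^2-\frac{r^2+a^2}{1+r^2}<0 .
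\]
Hence $V_\omega\ge\min(V_0,V_{\omega_+})$ in the stated range of $\omega$. Finally, $V_0\ge\Xi^2m^2(1-a^2/\Delta_-)\ge\frac12\Xi^2m^2$ for large $r$.
\end{proof}

\begin{corollary}\label{cor:q}
Assume \eqref{HRb}. For $u\in\HH_m$, uniformly in $m$,
\[
q(u,u)\gtrsim\|\sqrt{\Delta_-}\,\partial_ru\|^2+\|r^{-1}\mathring\nabla u\|^2+\jm\|u\|^2 .
\]
\end{corollary}

\begin{proof}
By Lemmas \ref{lem:twist} and \ref{lem:pot}, \eqref{qform} controls $\|u\|^2+\|r^{-1}\mathring\nabla u\|^2$, and in particular $\jm^2\|u/r\|^2$. Since $\Delta_-\vartheta^2\lesssim r^{-2}$, it then controls $\|\sqrt{\Delta_-}\,\partial_ru\|^2$. The last term is bounded by multiplying \eqref{unc} by $\jm$.
\end{proof}

\section{Microlocal estimates for all frequencies}\label{sec:all}
This section does not use \eqref{HRb}. Fix $r_1>r_+$ such that $(w\Delta_-)'\ge c>0$ on $I=[r_+,r_1]$. Fix also a cut-off $0\le\chi(r)\le1$ which equals $1$ near $r_+$ and vanishes for $r\ge r_1$.

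\subsection{The redshift estimate}
\begin{lemma}\label{lem:red}
Let $\Im\omega\ge0$ and $\lambda\ge0$, and let $y\in\HH_{rad}$ satisfy \eqref{weak}. Then
\begin{gather}
\lambda|y(r_+)|^2+\int_I|y'|^2dr\lesssim\int_I\Big(\Delta_-|y'|^2+(\lambda+\Lambda^2)|y|^2+|J|^2\Big)dr,\label{red}\\
\|r^2y'\|^2+\lambda\|y\|^2\lesssim\Lambda^2\|y\|^2+\|J\|^2 .\label{gard}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{ode}, the current $Q=w(\Delta_-|y'|^2-\lambda|y|^2)$ satisfies
\[
Q'=-\big((w\Delta_-)'+4w\Im k\big)|y'|^2-\lambda w'|y|^2+2\Re(\tilde J\bar y').
\]
Here $\Im k\ge0$, and $|\tilde J|\lesssim\Lambda|y|+|J|$ on $I$. Since $y'\in L^2(I)$, we have $\Delta_-|y'|^2\to0$ along a sequence $r\to r_+$. Integrating $(\chi Q)'$ therefore gives
\[
\lambda(w|y|^2)(r_+)+c\int_I\chi|y'|^2dr\le\int_I\Big(\chi'Q-\chi\lambda w'|y|^2+2\chi|\tilde J||y'|\Big)dr .
\]
Estimate \eqref{red} follows from Cauchy-Schwarz, because $\Delta_-\gtrsim1$ where $\chi\ne1$.

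Now take the real part of \eqref{weak} with $\eta=y$. The boundary term is non-negative and $|k|\lesssim\Lambda r^2$, so
\[
\|\sqrt{\Delta_-}\,y'\|^2+\lambda\|y\|^2\lesssim\Lambda\|r^2y'\|\|y\|+\|y\|^2+\|J\|^2 .
\]
Adding a small multiple of \eqref{red} puts $\|r^2y'\|^2$ on the left. Young's inequality then gives \eqref{gard}.
\end{proof}

\begin{corollary}\label{cor:gard}
For $\Im\omega\ge0$ and $u\in\DD_m$ we have $\|u\|_\HH\le e^{C\Lambda}\big(\|u\|+\|P(\omega)u\|\big)$.
\end{corollary}

\begin{proof}
Expand as in \eqref{expand}, but in the eigenfunctions $S_j$ belonging to frequency $0$. Then \eqref{weak} holds with $\lambda=\lambda_j(0)$, where the source is now $P(\omega)u+(\Theta_0-\Theta_\omega)u$. We have $|\Theta_0-\Theta_\omega|\lesssim\Lambda^2$, and the angular form at frequency $0$ controls $|\mathring\nabla S|^2$. Sum \eqref{gard} over $j$. Multiplication by $e^{\pm i\omega\arctan r}$ has norm at most $e^{C\Lambda}$ on $\LL$ and on $\HH$, so the claim follows.
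\end{proof}

\subsection{Propagation from the horizon}
\begin{proposition}\label{prop:prop}
For real $\omega$ and $u\in\DD_m$ we have $\|u\|\le e^{C\Lambda}\big(\|u\|_++\|P(\omega)u\|\big)$.
\end{proposition}

\begin{proof}
By Parseval's identity it suffices to prove $\|y\|\le e^{C\Lambda}\mathcal J$ for solutions of \eqref{weak}, where $\mathcal J=|y(r_+)|+\|J\|$. If $\lambda\ge C_1\Lambda^2$ with $C_1$ large, this follows from \eqref{gard}. Assume then that $\lambda\le C_1\Lambda^2$.

\emph{Step 1: the interval $I$.} By \eqref{ode}, $\xi=w\Delta_-y'$ solves $\xi'=2ik\xi/\Delta_-+\lambda wy+\tilde J$. Since $k$ is real, the singular term does not affect the modulus of $\xi$, and $|\xi|'\lesssim\Lambda^2|y|+|J|$. Moreover $\xi\to0$ along a sequence $r\to r_+$. With $s=r-r_+$ we obtain
\[
|y'(r)|\le\frac Cs\int_{r_+}^r\big(\Lambda^2|y|+|J|\big)\,d\tilde r .
\]
For $\kappa>0$ let $\mathcal M=\sup_Ie^{-\kappa\sqrt s}|y|$, which is finite. Using $\int_0^se^{\kappa\sqrt x}dx\le2\kappa^{-1}\sqrt s\,e^{\kappa\sqrt s}$, we find
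\[
|y'|\le\frac{C\Lambda^2\mathcal M}{\kappa\sqrt s}e^{\kappa\sqrt s}+\frac{C\|J\|}{\sqrt s},\qquad\text{hence}\qquad\mathcal M\le\frac{2C\Lambda^2}{\kappa^2}\mathcal M+C\mathcal J .
\]
Take $\kappa$ to be a large multiple of $\Lambda$. Then $\sup_I|y|+|y'(r_1)|\le e^{C\Lambda}\mathcal J$.

\emph{Step 2: the region $r\ge r_1$.} The function $z=\Delta_-y'-iky$ satisfies
\[
(wz)'=w\big(iky'+(\lambda+W_1)y-J\big).
\]
It follows that
\[
|y'|\lesssim r^{-4}|z|+\Lambda r^{-2}|y|,\qquad|z'|\lesssim(r^{-1}+\Lambda r^{-2})|z|+\Lambda^2|y|+|J| .
\]
So $\mathsf e=\Lambda|y|+r^{-2}|z|$ obeys $\mathsf e'\le C(r^{-1}+\Lambda r^{-2})\mathsf e+C|J|$. Gronwall's inequality and Step 1 give
\begin{equation}\label{pointw}
|y(r)|\le(1+r)^Ce^{C\Lambda}\mathcal J\qquad\text{for all } r\ge r_+ .
\end{equation}

\emph{Step 3: infinity.} By \eqref{unc} and \eqref{gard}, $\|y\|^2\lesssim\|y/r\|(\Lambda\|y\|+\|J\|)$. Hence either $\|y\|\le\|J\|$ or $\|y\|\le C_2\Lambda\|y/r\|$. In the second case the region $r\ge2C_2\Lambda$ contributes at most $\frac12\|y\|$ to the right hand side. The remaining region is estimated by \eqref{pointw}.
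\end{proof}

\section{Microlocal estimates for $\omega\approx\omega_+$}\label{sec:near}
In this section we assume \eqref{HRb} and take $\omega$ real. For small $\delta>0$ we consider two frequency ranges:
\begin{enumerate}[(A)]
\item $|\sigma|\le\delta$;
\item $|\sigma|\le\delta|m|$, and $\omega$ lies between $0$ and $\omega_+$.
\end{enumerate}
Range (B) has to be one-sided. If $r_+^2=|a|$, then $V_\omega$ is negative near the equator at infinity as soon as $\omega$ lies beyond $\omega_+$.

\begin{proposition}\label{prop:near}
There is a $\delta>0$ such that, in the ranges (A) and (B), the coefficients in \eqref{expand} satisfy
\begin{equation}\label{near}
\jm\|y\|^2+m^2|y(r_+)|^2\lesssim\jm^{-1}\|J\|^2+\int_I|J|^2dr .
\end{equation}
\end{proposition}

\begin{proof}
Constants in this proof are independent of $\delta\le1$. In both ranges $|\sigma|\le\delta\jm$ and $\Lambda\lesssim\jm$. We replace $k$ by a function which vanishes at the horizon,
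\[
\tilde k=k-\sigma(r^2+a^2)\chi=k_++\sigma(r^2+a^2)(1-\chi).
\]
Then $\tilde k^2/\Delta_-\lesssim\jm^2$ and
\begin{equation}\label{pert}
\frac{|\tilde k^2-k_+^2|}{\Delta_-}+|\Theta_\omega-\Theta_{\omega_+}|\lesssim|\sigma|\jm .
\end{equation}
We claim that, for small $\delta$,
\begin{equation}\label{claim}
\lambda-\frac{\tilde k^2}{\Delta_-}\ge\frac{cm^2}{r^2}-C_3\delta\jm .
\end{equation}
By \eqref{lam}, \eqref{pert} and Lemma \ref{lem:pot}, the left hand side is at least $cm^2r^{-2}-C|\sigma|\jm$. This proves \eqref{claim} in range (A). In range (B) the error is at most $2C\delta m^2$, which is absorbed by the main term for $r\le\max(r_1,R_2)$. For larger $r$ we have $\tilde k=k$, and we use \eqref{lam} and the second part of Lemma \ref{lem:pot}.

Put $\mathcal V=\lambda-\tilde k^2/\Delta_-+W_1+C_3\delta\jm$. By \eqref{claim} and Lemma \ref{lem:twist}, $\mathcal V\gtrsim1+m^2r^{-2}$. Since $\lambda\le\mathcal V+C\jm^2$, we also have $\mathcal V\gtrsim\lambda+\jm^2$ on $I$. Define
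\[
\mathcal N^2=\int\Big(\Delta_-\Big|y'-\frac{i\tilde k}{\Delta_-}y\Big|^2+\mathcal V|y|^2\Big)w\,dr,\qquad\mathcal J_I^2=\int_I|J|^2dr .
\]
Note that $\big||y|'\big|\le|y'-i\tilde ky/\Delta_-|$. Thus \eqref{unc} and \eqref{red} give, respectively,
\begin{equation}\label{Ncontrols}
\jm\|y\|^2\lesssim\mathcal N^2,\qquad\lambda|y(r_+)|^2+\int_I\big(|y'|^2+\jm^2|y|^2\big)dr\lesssim\mathcal N^2+\mathcal J_I^2 .
\end{equation}
Take the real part of \eqref{weak} with $\eta=y$, and use \eqref{square} with $\tilde k$ in place of $k$. This yields
\begin{align*}
\mathcal N^2&\le\|J\|\|y\|+C_3\delta\jm\|y\|^2+C|\sigma|\int_I|y'||y|\,dr\\
&\le C\jm^{-1/2}\|J\|\,\mathcal N+C\delta\big(\mathcal N^2+\mathcal J_I^2\big).
\end{align*}
For small $\delta$ we conclude that $\mathcal N^2\lesssim\jm^{-1}\|J\|^2+\mathcal J_I^2$. Finally, if $m\ne0$, then $\lambda\ge\lambda_*-C\delta\jm^2\gtrsim m^2$ by \eqref{lam}, \eqref{Thplus} and \eqref{pert}. So \eqref{near} follows from \eqref{Ncontrols}.
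\end{proof}

We fix this $\delta$ from now on.

\begin{corollary}\label{cor:res}
Assume \eqref{HRb}. For all real $\omega$, all $m$ and all $u\in\DD_m$,
\[
\|u\|_\HH\le e^{C\Lambda}\|P(\omega)u\| .
\]
\end{corollary}

\begin{proof}
By Corollary \ref{cor:gard} it suffices to bound $\|u\|$. If $|\sigma|\le\delta$, sum \eqref{near} over $j$. If $|\sigma|\ge\delta$, the imaginary part of \eqref{pencil} with $\eta=u$ gives $\delta\|u\|_+^2\le\|P(\omega)u\|\|u\|$. Insert this in Proposition \ref{prop:prop} and apply Young's inequality.
\end{proof}

\section{Proof of Theorem \ref{thm1}: Logarithmic decay}\label{sec:proof1}
We abbreviate $E(t^\star)=E[\psi](t^\star)$.

\subsection{Uniform boundedness}
By orthogonality and density it suffices to prove \eqref{bounded} for solutions $v\in C^2([0,\infty);\HH_m)$, with a constant independent of $m$. Proposition \ref{prop:wp} gives
\begin{equation}\label{local}
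E(t_2)\lesssim E(t_1)\qquad\text{for }0\le t_2-t_1\le2 ,
\end{equation}
so we need only estimate $E(\tau)$ for $\tau\ge2$.

\emph{Step 1: the $K$-energy.} From \eqref{enid}, Corollary \ref{cor:q} and \eqref{redphys} we obtain, at all times,
\begin{equation}\label{Kbound}
\|Kv\|^2+\|r^2\partial_rv\|^2+\|r^{-1}\mathring\nabla v\|^2+\jm\|v\|^2+\int_0^\infty\|Kv\|_+^2dt^\star\lesssim E(0).
\end{equation}
Since $Tv=Kv-im\Omega v$, this has two consequences. The energy in any fixed bounded range of $r$ is $\lesssim E(0)$, and the total energy is $\lesssim\jm E(0)$; for the latter note that \eqref{qform} also controls $\|\partial_\theta v\|^2$. By \eqref{F},
\begin{equation}\label{Fbound}
\int\Big(\jm^{-1}\|F\|^2+\|\mathbf 1_IF\|^2\Big)dt^\star\lesssim E(0).
\end{equation}
The trace inequality and \eqref{Kbound} give $\|v\|_+^2\lesssim E(0)$. Hence
\begin{equation}\label{Kflux}
\int\sigma^2\|\hat v\|_+^2d\omega=\int\|Kv^\tau\|_+^2dt^\star\lesssim E(0).
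\end{equation}

\emph{Step 2: the $T$-energy.} By \eqref{Tfar} and Step 1, $cE(t^\star)\le E_T(t^\star)+CE(0)$. The function $-T(\chi_\tau^2)$ is non-negative on $[\tau-1,\tau]$, with integral $1$. Average the last inequality against it, use \eqref{local} and integrate by parts. By \eqref{enid},
\[
cE(\tau)\le CE(0)+\int\chi_\tau^2\,\frac{dE_T}{dt^\star}\,dt^\star=CE(0)-2\int\chi_\tau^2\Re\langle Kv,Kv-i\omega_+v\rangle_+\,dt^\star .
\]
We discard the term $-2\chi_\tau^2\|Kv\|_+^2$. Since $\Re\langle v,iv\rangle_+=0$, we have $\chi_\tau^2\Re\langle Kv,iv\rangle_+=\Re\langle Kv^\tau,iv^\tau\rangle_+$. Plancherel's theorem now gives
\begin{equation}\label{Tflux}
cE(\tau)\le CE(0)+2\int(-\sigma\omega_+)\|\hat v\|_+^2\,d\omega .
\end{equation}

\emph{Step 3: the flux.} Outside range (B) we have $\sigma\omega_+\ge0$, or $|\sigma|\ge|\omega_+|$, or $|\sigma|\ge\delta|m|$. In each case $-\sigma\omega_+\le C\sigma^2$, and \eqref{Kflux} applies. In range (B) we have $|\sigma\omega_+|\lesssim m^2$. Summing \eqref{near} over $j$ gives
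\[
m^2\|\hat v\|_+^2\lesssim\jm^{-1}\|\hat F\|^2+\|\mathbf 1_I\hat F\|^2 ,
\]
and the integral of the right hand side over $\omega$ is bounded by \eqref{Fbound}. Thus \eqref{Tflux} yields \eqref{bounded}.

\subsection{The decay estimate}
Let $\psi$ be a solution with $\mathcal E_n[\psi]<\infty$, and let $\tau\ge4$ and $L>0$. Implicit constants may now depend on $n$. Apply \eqref{bounded} starting from each time in $[1,\tau-1]$. With Plancherel's theorem this gives
\[
\tau E(\tau)\lesssim\int_1^{\tau-1}E(t^\star)\,dt^\star\le\sum_m\int\Big(\|\hat v_m\|_\HH^2+\omega^2\|\hat v_m\|^2\Big)d\omega .
\]
By Corollary \ref{cor:res}, \eqref{F} and \eqref{bounded}, the frequencies $|\omega|+|m|\le L$ contribute
\[
\lesssim e^{C_4L}\int\|F\|^2dt^\star\lesssim e^{C_4L}E(0).
\]
For the other frequencies $L^{2n}\lesssim\omega^{2n}+m^{2n}$, so they contribute
\[
\lesssim L^{-2n}\int\Big(E[T^n(\chi_\tau\psi)]+E[\Phi^n(\chi_\tau\psi)]\Big)dt^\star\lesssim\tau L^{-2n}\mathcal E_n[\psi].
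\]
Here we applied \eqref{bounded} to the solutions $T^j\psi$, $j\le n$, and $\Phi^n\psi$. Altogether
\[
E(\tau)\lesssim\big(\tau^{-1}e^{C_4L}+L^{-2n}\big)\mathcal E_n[\psi].
\]
The choice $L=(2C_4)^{-1}\log\tau$ proves \eqref{decay} for $\tau\geq4$. For $2\le\tau\le4$ it follows from \eqref{bounded}.

\subsection{Optimality of the rate}
As in \cite{HS2}, we construct axisymmetric quasimodes. Let $m=0$ and $\omega\ge0$, and let $r^\star(r)$ be a primitive of $(r^2+a^2)/\Delta_-$. By \eqref{square}, the substitution $y=e^{i\omega r^\star}z$ turns the form in \eqref{weak}, away from the horizon, into
\[
\int\Big(\Delta_-|z'|^2+(\lambda+W_1-\omega^2\Gamma)|z|^2\Big)w\,dr,\qquad\Gamma=\frac{(r^2+a^2)^2}{\Delta_-}=1-\frac{\Xi}{r^2}+O(r^{-3}).
\]
Fix $R$ with $\Gamma<1$ on $[R,\infty)$. Let $-\nu(\omega)$ be the lowest eigenvalue of this form with $\lambda=0$, taken on $[R,\infty)$ with $z(R)=0$. It exists by Lemma \ref{lem:unc} and is continuous in $\omega$. We have $\nu(0)<0$ and $\nu(\omega)\le\omega^2$. Trial functions supported at large $r$ show that $\nu(\omega)/\omega^2\to1$ as $\omega\to\infty$.

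On the other hand $0\le\Theta_\omega\le a^2\omega^2$, so $\lambda_j(0)\le\lambda_j(\omega)\le\lambda_j(0)+a^2\omega^2$. Since $a^2<1$, for each $j$ there is an $\omega_j>0$ with $\nu(\omega_j)=\lambda_j(\omega_j)$. Moreover $\omega_j^2\ge\lambda_j(0)\to\infty$.

Let $j$ be large, $\omega=\omega_j$ and $\lambda=\lambda_j(\omega)$, and let $z$ be the real normalised ground state. On $[R,R+2]$ we have $\lambda+W_1-\omega^2\Gamma\ge c\omega^2$. Test the equation for $z$ with $\eta^2z$, where $\eta=\max(e^{\epsilon\omega(R+2-r)}-1,0)$. This gives the Agmon estimate
\[
\int\big(\Delta_-|(\eta z)'|^2+c\omega^2\eta^2z^2\big)w\,dr\le\int\Delta_-(\eta')^2z^2w\,dr\le C\epsilon^2\omega^2\int(\eta^2+1)z^2w\,dr .
\]
For small $\epsilon$ it follows that $\|z\|_{H^1(R,R+1)}\lesssim e^{-c\omega}$. Hence
\[
u=e^{i\omega(r^\star-\arctan r)}\,\zeta(r-R)\,z(r)\,S_j\ \in\DD_0
\]
satisfies $\|u\|\ge\frac12$ and $\|P(\omega)u\|\lesssim e^{-c\omega}$.

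Let $U=(u,-i\omega u)$, so that $(\mathcal A+i\omega)U=(0,-\beta^{-1}P(\omega)u)$. By Duhamel's formula and \eqref{bounded}, in the norm of $\HH\times\LL$,
\[
\|e^{t\mathcal A}U-e^{-i\omega t}U\|\lesssim te^{-c\omega}\|U\| .
\]
Fix $\kappa\in C_c^\infty(0,1)$ with $\int\kappa(s)e^{-is}ds=1$, and let $\psi$ be the solution with data $\int\kappa(s)e^{s\mathcal A/\omega}U\,ds$. Integration by parts in $s$ gives $\mathcal E_n[\psi]\lesssim\omega^{2n}\|U\|^2$. At the time $t_j=e^{c\omega/2}$ we still have $E[\psi](t_j)\ge\frac12\|U\|^2$. Since $\omega\sim\log t_j$, this proves \eqref{sharp}. \qed

\section{Proof of Theorem \ref{thm2}: Exponentially growing solutions}\label{sec:proof2}
Assume $r_+^2<|a|$.

\begin{lemma}\label{lem:neg}
For all sufficiently large $|m|$, the form $q$ takes a negative value on $\HH_m$.
\end{lemma}

\begin{proof}
The function $V_{\omega_+}/\lambda_*$ does not depend on $m$. By \eqref{Thplus} and \eqref{kplus}, it tends to $1-a^2/r_+^4<0$ as $r\to\infty$ along $\theta=\pi/2$. Choose a smooth $\eta(r,\theta)\not\equiv0$, compactly supported in $r>r_+$ and in the region where this function is negative. For $u=e^{im(\phi-\int\vartheta\,dr)}\eta$, formula \eqref{qform} gives $q(u,u)\le C-cm^2$.
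\end{proof}

If $P(\omega)u=0$, then $fe^{-i\omega t^\star}u$ is a finite energy solution. Theorem \ref{thm2} is therefore a consequence of Lemma \ref{lem:neg} and the next proposition.

\begin{proposition}\label{prop:herg}
Fix $m$, and suppose that $P(\omega):\DD_m\to\LL_m$ is injective for all $\Im\omega>0$. Then $q\ge0$ on $\HH_m$.
\end{proposition}

\begin{proof}
Constants may depend on $m$ in this proof. We will use the following compactness property.
\begin{itemize}
\item[$(\ast)$] Let $\omega_n\to\omega$ with $\Im\omega_n\ge0$. Let $u_n\in\DD_m$ satisfy $\|u_n\|_\HH=1$ and $\|P(\omega_n)u_n\|\to0$. Then a subsequence converges weakly in $\HH$ to some $u\in\DD_m$ with $u\neq0$ and $P(\omega)u=0$.
\end{itemize}
Indeed, $\liminf\|u_n\|>0$ by Corollary \ref{cor:gard}, so the weak limit is non-zero by Lemma \ref{lem:unc}. The equation follows by passing to the limit in \eqref{pencil}.

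\emph{Step 1: $P(\omega)^{-1}:\LL_m\to\HH_m$ exists and is holomorphic for $\Im\omega>0$.} Consider $\mathcal A$ on $\HH_m\times\LL_m$. Its resolvent set contains all $s$ with $\Re s$ large. If its spectrum met $\{\Re s>0\}$, it would have a boundary point $s=-i\omega$ there. Boundary points of the spectrum are approximate eigenvalues, so there would be unit vectors $(u_n,\tilde u_n)$ with $(\mathcal A+i\omega)(u_n,\tilde u_n)\to0$. The first component gives $\tilde u_n+i\omega u_n\to0$ in $\HH$, and in particular $\liminf\|u_n\|_\HH>0$. The second then gives $P(\omega)u_n\to0$. By $(\ast)$ this contradicts injectivity. Hence $\mathcal A+i\omega$ is invertible for $\Im\omega>0$, and $P(\omega)^{-1}F$ is the first component of $(\mathcal A+i\omega)^{-1}(0,-\beta^{-1}F)$.

\emph{Step 2: a bound up to the real axis.} By \eqref{kplus}, the potential in \eqref{qform} is bounded below. So we can choose $R>0$ with
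\begin{equation}\label{Rchoice}
q(u,u)+R^2\langle\beta u,u\rangle\ge0\qquad\text{for all }u\in\HH_m .
\end{equation}
Let $\mathbb D=\{|\sigma|<R,\ \Im\sigma>0\}$. We claim that
\begin{equation}\label{simplepole}
|\sigma|\,\|u\|_\HH\le C\|P(\omega_++\sigma)u\|\qquad\text{for }\sigma\in\mathbb D,\ u\in\DD_m .
\end{equation}
If not, there are $\sigma_n\in\mathbb D$ with $\sigma_n\to\sigma$, and $u_n$ with $\|u_n\|_\HH=1$ and $\sigma_n^{-1}P(\omega_++\sigma_n)u_n\to0$. By $(\ast)$ we may assume that $u_n\rightharpoonup u\ne0$ with $P(\omega_++\sigma)u=0$. By hypothesis $\sigma$ is real.

If $\sigma\ne0$, the imaginary part of \eqref{pencil} with $\eta=u$ shows that $\|u\|_+=0$. If $\sigma=0$, then $q(u,\cdot)=0$, and so $q(u_n,u)=0$ because $q$ is Hermitian. Therefore
\[
0=\lim_{n\to\infty}\sigma_n^{-1}\langle P(\omega_++\sigma_n)u_n,u\rangle=q_1(u,u)-i\|u\|_+^2 .
\]
Since $q_1(u,u)$ is real, again $\|u\|_+=0$. In both cases Proposition \ref{prop:prop} gives $u=0$. This contradiction proves \eqref{simplepole}.

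\emph{Step 3: the minimum principle.} Fix $F\in\LL_m$ and put
\[
u_\sigma=P(\omega_++\sigma)^{-1}F,\qquad\gamma(\sigma)=\sigma\langle u_\sigma,F\rangle .
\]
The function $\gamma$ is holomorphic for $\Im\sigma>0$, and it is bounded on $\mathbb D$ by \eqref{simplepole}. From \eqref{pencil},
\begin{equation}\label{imgamma}
\Im\gamma(\sigma)=\Im\sigma\,\Big(q(u_\sigma,u_\sigma)+|\sigma|^2\langle\beta u_\sigma,u_\sigma\rangle\Big)+|\sigma|^2\|u_\sigma\|_+^2 .
\end{equation}
By \eqref{Rchoice}, this is non-negative on the arc $|\sigma|=R$, $\Im\sigma>0$. By \eqref{simplepole}, it is at least $-C|\sigma|^{-2}\Im\sigma\,\|F\|^2$ in $\mathbb D$. Hence $\liminf\Im\gamma\ge0$ at every boundary point of $\mathbb D$ other than $0$. Apply the minimum principle to the harmonic function $\Im\gamma+\epsilon\log(R/|\sigma|)$ and let $\epsilon\to0$. We conclude that $\Im\gamma\ge0$ in $\mathbb D$, for every $F$.

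\emph{Step 4: conclusion.} Given $u\in\DD_m$ and $0<s<R$, take $F=P(\omega_++is)u$ and evaluate \eqref{imgamma} at $\sigma=is$. This gives
\[
q(u,u)+s^2\langle\beta u,u\rangle+s\|u\|_+^2\ge0 .
\]
Letting $s\to0$ yields $q(u,u)\ge0$. The domain of a generator is dense, so $\DD_m$ is dense in $\HH_m$, and the proposition follows.
\end{proof}

\end{document}
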